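\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{On the finiteness properties of mapping class groups of stabilised $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any closed, simply-connected, smooth $4$-manifold and let $X_n = X \# n(S^2 \times S^2)$. We prove that for all large $n$ the mapping class group $M(X_n)$ is not finitely presented, and that the stabiliser in $M(X_n)$ of every non-zero degree two cohomology class is not finitely generated, provided one of $b_\pm(X_n)$ is not $1$, $5$ or $9$ modulo $16$. We also find new infinite families of simply-connected $4$-manifolds for which the whole mapping class group is not finitely generated, including examples with $b_+ \equiv b_- \equiv 1 \pmod 4$. Finally, with no congruence condition, we prove that $B\Diff(X_n)$ is not of finite type for all large $n$.
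\end{abstract}

\maketitle

\section{Introduction}

Unless stated otherwise, $4$-manifolds in this paper are closed, oriented, smooth and simply-connected. We write $\Diff(X)$ for the group of orientation preserving diffeomorphisms of $X$ and $M(X) = \pi_0(\Diff(X))$ for the mapping class group. It acts on the lattice $L_X = H^2(X;\Z)$. We abbreviate $S^2 \times S^2$ to $S$.

In high dimensions the mapping class group of a closed simply-connected manifold is finitely presented \cite{sul}. Dimension four is different. After Ruberman had found infinitely generated Torelli groups \cite{rub2}, Baraglia \cite{bar1} proved that $M(2n\CP \# 10n\CPb)$ is not finitely generated for odd $n \ge 3$, and Konno \cite{kon} independently proved the same for $E(n) \# S$, $n \ge 2$. Baraglia--Tomlin \cite{bt} added the case $n=1$. More recently Baraglia \cite{bar2} treated $4n\CP \# 20n\CPb$ for $n \ge 1$ and $(4n-1)\CP \# (20n-1)\CPb$ for $n \ge 2$. All of these manifolds satisfy $b_- = 5b_+$ or $b_- = 5b_+ + 4$. Our first result adds the lines $b_- = 5b_+ + 8$ and $b_- = 5b_+ + 12$.

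\begin{theorem}\label{thm:fg}
Let $n \ge 2$ and suppose that one of the following holds:
\[
j = 0; \qquad j \in \{1,2\} \text{ and } n \text{ is even}; \qquad j = 3 \text{ and } n \equiv 2 \pmod 8.
\]
Let $X = (2n+3j)\CP \# (10n+19j)\CPb$, or let $n = 2m$ and $X = (m+j)K3 \# mS$. Then $M(X)$ is not finitely generated.
\end{theorem}

The case $j=0$ and the non-spin case of $j=1$ are contained in the papers just cited. To our knowledge the cases $j=2,3$ are new, and $j=3$ gives the first examples with $b_+ \equiv b_- \equiv 1 \pmod 4$. The smallest of these are $4K3 \# S$ and $13\CP \# 77\CPb$.

Our main result is not tied to any relation between $b_+$ and $b_-$. Call an integer \emph{good} if it is not congruent to $1$, $5$ or $9$ modulo $16$.

\begin{theorem}\label{thm:main}
For every $4$-manifold $X$ there is an $n_0$ with the following property. If $n \ge n_0$ and at least one of the Betti numbers $b_\pm$ of $X_n = X \# nS$ is good, then:
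\begin{itemize}
\item[(1)] $M(X_n)$ is not finitely presented. In fact it is not of type $FP_2$ over any non-zero commutative ring.
\item[(2)] For every non-zero $\alpha \in L_{X_n}$, the stabiliser of $\alpha$ in $M(X_n)$ is not finitely generated.
\end{itemize}
\end{theorem}

The congruence condition holds for every $n$ if the signature of $X$ is not divisible by $4$. Part (2) applies in particular to the group of mapping classes preserving a spin$^c$-structure which is not spin. Both parts fail in the topological category, where the corresponding groups are arithmetic \cite{fre,qui}. For sums of projective planes we can be more explicit.

\begin{theorem}\label{thm:cp}
Conclusions (1) and (2) of Theorem \ref{thm:main} hold for $a\CP \# b\CPb$ in each of the following cases:
\begin{itemize}
\item[(i)] $a = 2n+3j$ and $b \ge 5a + 4j$, with $n,j$ as in Theorem \ref{thm:fg}. This includes all even $a \ge 4$ and $b \ge 5a$.
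\item[(ii)] $a$ is good and $b \ge a \ge a_0$, where $a_0$ is an absolute constant.
\end{itemize}
\end{theorem}

For the classifying space, the congruence condition can be dropped. The next result should be compared with Konno's theorem that $H_k(B\Diff(E(n) \# kS);\Z)$ is not finitely generated \cite{kon}.

\begin{theorem}\label{thm:bdiff}
For every $4$-manifold $X$ and all sufficiently large $n$, the space $B\Diff(X \# nS)$ is not homotopy equivalent to a CW complex with finite $4$-skeleton.
\end{theorem}

\begin{remark}
The statement one would most like is that $M(X \# nS)$ is not finitely generated for every $X$ and all large $n$. We do not prove this. Like the earlier proofs, our proof of Theorem \ref{thm:fg} needs infinitely many $M(X)$-orbits of characteristic elements of a fixed square. By theorems of Wall \cite{wall1,wall2}, on the manifolds in question this is possible only if the square is zero, and that is what forces $b_- = 5b_+ + 4j$. We also do not know whether the congruence condition in Theorem \ref{thm:main} is needed. Finally, unlike \cite{bar1,bar2,bt,kon}, we make no assertion about abelianisations.
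\end{remark}

The new idea behind Theorem \ref{thm:main} is to use \emph{pairs} of characteristic elements, of which there are infinitely many orbits even when the square is non-zero. We show that if $M(X)$ is finitely presented, then up to the action of $M(X)$ only finitely many pairs can be detected by Seiberg--Witten theory on a common mapping class of finite order. The model for this is the theorem of Baumslag and Cornulier \cite{baum,cor} that a permutational wreath product can be finitely presented only if there are finitely many orbits on pairs. The mapping classes we use go back to Ruberman \cite{rub1} and Baraglia--Konno \cite{bk1}, and varying them by logarithmic transforms is the idea of \cite{bar1,kon}. Symplectic geography was used to study stabilisations in \cite{hkw,kl}.

\subsection{Structure of the paper}
In Section \ref{sec:mono} we define monopole classes of a mapping class and show how finiteness properties restrict them. In Section \ref{sec:order} we produce monopole classes using the families Bauer--Furuta invariant. Theorems \ref{thm:fg} and \ref{thm:cp}(i) are proved in Section \ref{sec:nfg}, Theorems \ref{thm:main} and \ref{thm:cp}(ii) in Section \ref{sec:stab}, and Theorem \ref{thm:bdiff} in Section \ref{sec:bdiff}.

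\section{Monopole classes of mapping classes}\label{sec:mono}

We identify a spin$^c$-structure on $X$ with its first Chern class, a characteristic element $c \in L_X$. For a metric $g$, let $\mathcal{B}(g)$ be the set of $c$ for which the unperturbed Seiberg--Witten equations have a solution, possibly reducible. Diffeomorphisms act on metrics and on $L_X$ by push-forward, and $\mathcal{B}(\phi g) = \phi \mathcal{B}(g)$.

\begin{lemma}\label{lem:finite}
Let $e \in \Z$ and let $K$ be a compact set of metrics. Only finitely many $c$ with $c^2 = e$ belong to $\mathcal{B}(g)$ for some $g \in K$.
\end{lemma}
\begin{proof}
Let $c^+$ be the self-dual part of the harmonic representative of $c$ and let $s_g$ be the scalar curvature. If $c \in \mathcal{B}(g)$, the Weitzenb\"ock formula gives the standard estimate $32\pi^2 \|c^+\|^2 \le \int_X s_g^2$. We have $\|c\|^2 = 2\|c^+\|^2 - e$, and the norms on $H^2(X;\mathbb{R})$ defined by the metrics in $K$ are uniformly equivalent. So $c$ lies in a bounded subset of $L_X$.
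\end{proof}

The following is a one-parameter version of Kronheimer's notion of a monopole class \cite{kro}.

\begin{definition}
Let $f \in M(X)$. A characteristic element $c$ with $f(c) = c$ is a \emph{monopole class of $f$} if the following holds. For every diffeomorphism $\phi$ representing $f$ and every piecewise smooth path of metrics $g_t$ with $g_1 = \phi g_0$, there is a $t \in [0,1]$ with $c \in \mathcal{B}(g_t)$.
\end{definition}

This notion is invariant under conjugation by diffeomorphisms. Recall that a group is of type $FP_2$ over a non-zero commutative ring $R$ if and only if it has a finite generating set and a finite set of relations whose Cayley $2$-complex $\mathcal{K}$ satisfies $H_1(\mathcal{K};R) = 0$. Finitely presented groups have this property.

\begin{theorem}\label{thm:orbits}
Let $G$ be a subgroup of $M(X)$ and let $e \in \Z$.
\begin{itemize}
\item[(1)] Suppose $G$ is finitely generated. Then the monopole classes of square $e$ of the non-trivial elements of $G$ lie in finitely many $G$-orbits.
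\item[(2)] Suppose $G$ is of type $FP_2$ over $R$. Consider pairs $(c,c')$ such that $c$ and $c'$ have square $e$ and are monopole classes of a common non-trivial element of $G$ of finite order. These pairs lie in finitely many $G$-orbits.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\Sigma$ be a finite generating set and fix a metric $g_0$. For each $s \in \Sigma$ choose a representative $\phi_s$ and a smooth path of metrics $\gamma_s$ from $g_0$ to $\phi_s g_0$. Let $A$ be the set of $c$ of square $e$ which lie in $\mathcal{B}(g)$ for some $g$ on one of these paths. By Lemma \ref{lem:finite}, $A$ is finite. The Cayley graph has an edge $(h,s)$ from $h$ to $hs$ for each $h \in G$ and $s \in \Sigma$. We call $(h,s)$ a \emph{$c$-edge} if $c \in hA$.

We claim that if $c$ is a monopole class of $f \in G \setminus \{1\}$ with $c^2 = e$, and $h \in G$, then every edge path from $h$ to $fh$ contains a $c$-edge. Let the vertices of the path be $h_0 = h, \dots, h_m = fh$, with $h_i = h_{i-1}s_i^{\epsilon_i}$ and $\epsilon_i = \pm 1$. Choose a representative $\psi_0$ of $h$ and put $\psi_i = \psi_{i-1}\phi_{s_i}^{\epsilon_i}$. Join $\psi_{i-1}g_0$ to $\psi_i g_0$ by $\psi_{i-1}\gamma_{s_i}$ if $\epsilon_i = 1$, and by the reverse of $\psi_i \gamma_{s_i}$ if $\epsilon_i = -1$. The concatenation runs from $g = \psi_0 g_0$ to $\psi_m\psi_0^{-1} g$, and $\psi_m\psi_0^{-1}$ represents $f$. Hence $c \in \mathcal{B}(g')$ for a metric $g'$ on one of the pieces, and the corresponding edge is a $c$-edge. This proves the claim. In particular $c \in GA$, which proves (1).

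For (2), choose $\Sigma$ and finitely many relations with $H_1(\mathcal{K};R) = 0$. Let $\ell \ge 1$ bound the lengths of the relations and let $A'$ be the union of the sets $wA$ over all $w \in G$ of word length at most $\ell$. This is a finite set. Let $c,c'$ be monopole classes of square $e$ of an element $f \neq 1$ of finite order. If some closed cell of $\mathcal{K}$ contains a $c$-edge $(h,s)$ and a $c'$-edge $(h',s')$, then $h^{-1}h'$ has length at most $\ell$, so $(c,c') \in h(A' \times A')$. It therefore suffices to show that such a cell exists.

Suppose not. Let $\mathcal{K}_c$ be the union of the closed cells that contain no $c$-edge, and define $\mathcal{K}_{c'}$ likewise. These subcomplexes contain all the vertices, and they cover $\mathcal{K}$. They are $f$-invariant, because $f$ fixes $c$ and $c'$. Form the bipartite graph $\Lambda$ with vertex set $\pi_0(\mathcal{K}_c) \sqcup \pi_0(\mathcal{K}_{c'})$ and edge set $\pi_0(\mathcal{K}_c \cap \mathcal{K}_{c'})$. Since $H_1(\mathcal{K};R) = 0$, the Mayer--Vietoris sequence gives an exact sequence
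\[
0 \to H_0(\mathcal{K}_c \cap \mathcal{K}_{c'};R) \to H_0(\mathcal{K}_c;R) \oplus H_0(\mathcal{K}_{c'};R) \to R \to 0.
\]
The first map is the cellular boundary map of $\Lambda$, so $\Lambda$ is a tree. Now $f$ has finite order and preserves the bipartition, so it fixes a vertex of $\Lambda$. By symmetry we may assume that this vertex is a component of $\mathcal{K}_c$. If $h \in G$ lies in this component then so does $fh$, and the two are joined by an edge path with no $c$-edge. This contradicts the claim.
\end{proof}

\section{Mapping classes of finite order}\label{sec:order}

Let $Y$ be a $4$-manifold with $b_+(Y) > 1$. We call a characteristic element $c \in L_Y$ an \emph{odd class} if $c^2 = 2\chi(Y) + 3\sigma(Y)$, so that the moduli space has expected dimension zero, and $SW(Y,c)$ is odd. For example $0$ is an odd class on $K3$. For $0 \le j \le 3$ put $N_j = jK3 \# S$. We say that a pair $(b,j)$ is \emph{admissible} if one of the following holds:
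\[
j = 0 \text{ and } b \ge 3 \text{ is odd}; \quad j \in \{1,2\} \text{ and } b \equiv 3 \!\!\pmod 4; \quad j = 3 \text{ and } b \equiv 3 \!\!\pmod{16}.
\]

We use two orientation preserving involutions. The first is the product of two reflections on $S$. The second exchanges the summands of $K3 \# K3$. To construct it, take a rotation of $S^4$ through $\pi$ and replace two disjoint balls that it exchanges by punctured $K3$ surfaces. Isotope these involutions to diffeomorphisms $\rho$ and $\tau$ which are the identity on a ball. We can then regard $\rho$ and $\tau$ as diffeomorphisms of $Y \# N_j$ with disjoint supports, where $\tau$ is defined for $j \ge 2$. Define $f_Y \in M(Y \# N_j)$ by
\[
f_Y = \begin{cases} \rho & \text{if } j = 0,1, \\ \tau\rho & \text{if } j = 2,3. \end{cases}
\]

Up to isotopy relative to the boundary, a diffeomorphism of a punctured $4$-manifold which becomes isotopic to the identity on the closed manifold is a power of the boundary Dehn twist. This twist has order at most $2$ (see \cite{gia} or \cite[\S 7]{bar1}). Hence $f_Y^4 = 1$. Also $f_Y \neq 1$, since it acts as $-1$ on $L_S$. It acts trivially on $L_Y$. As $N_j$ is spin, a characteristic element of $L_Y$ is characteristic in $L_Y \oplus L_{N_j}$.

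\begin{theorem}\label{thm:mono}
If $(b_+(Y),j)$ is admissible, then every odd class $c$ on $Y$ is a monopole class of $f_Y$.
\end{theorem}

For $j=0$ this also follows from the gluing formula of \cite{bk1}. A non-equivariant version of the computation below appears in \cite[\S 2]{bar2}, as does the device of pairing $\rho$ with a second diffeomorphism that reverses the orientation of $H^+$. For $j = 3$ we need the circle action.

\begin{proof}
Put $Z = Y \# jK3$, $b = b_+(Z)$ and $D = (c^2 - \sigma(Z))/8 = (b+1+j)/2$. For a vector space or vector bundle $V$, let $S^V$ be its fibrewise one-point compactification. The Bauer--Furuta invariant $BF(Z,c)$ lies in the group $\Pi$ of $S^1$-equivariant stable maps $S^{\mathbb{C}^D} \to S^{\mathbb{R}^b}$. We use the following facts from \cite{bf} and \cite[Propositions 4.4, 4.5]{bau}.
\begin{itemize}
\item If $j=0$, then $\Pi \cong \Z$ and $BF(Z,c) = \pm SW(Y,c)$.
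\item If $j=1$, then the image of $BF(Z,c)$ in the stable stem $\pi_2^s \cong \Z_2$ is $\eta^2 \neq 0$.
\item If $j = 2$ or $3$, then $BF(Z,c) \neq 0$. (For $j=3$ admissibility says that $8$ divides $D$. The invariant is then the image of $\eta^3 = 12\nu$ in $\Pi \cong \Z_{\gcd(24,D)}$.)
\end{itemize}
Thus
\begin{equation}\label{equ:bf}
BF(Z,c) \notin 2\Pi \ \text{ if } j \le 1, \qquad BF(Z,c) \neq 0 \ \text{ if } j \ge 2.
\end{equation}

Let $E \to S^1$ be the mapping torus of $f_Y$, with the fibrewise spin$^c$-structure determined by $c$. Its families Bauer--Furuta invariant $BF(E)$ lies in the group $\Pi(E)$ of fibrewise equivariant stable maps $S^{\mathrm{ind}} \to S^{H^+}$ over $S^1$, where $\mathrm{ind}$ is the index bundle of the Dirac operator (see \cite{bk2,tom}). Suppose $c$ is not a monopole class of $f_Y$. After reparametrisation, a path of metrics without solutions gives a fibrewise metric on $E$ for which the monopole map has no zeros. By properness the monopole map is then bounded away from zero, so a sufficiently good finite-dimensional approximation misses the zero section and is null-homotopic (compare \cite{il}). Hence it suffices to prove that $BF(E) \neq 0$.

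The family $E$ is the fibrewise connected sum of $E_Z$, the mapping torus of the identity or of $\tau$ on $Z$, and $E_S$, the mapping torus of $\rho$. The sum is taken along sections whose normal bundles and spin$^c$-structures are identified. In this situation Tomlin's formula \cite[Theorem 1.1]{tom} states that $BF(E)$ is the fibrewise smash product $BF(E_Z) \wedge BF(E_S)$.

The family $E_S$ is isomorphic to the mapping torus of an isometry of the standard metric on $S$. It is therefore a spin family with fibrewise positive scalar curvature, and its bundle $H^+$ is the M\"obius line bundle $\lambda$. Multiply the quadratic part of its monopole map by $t \in [0,1]$. For $t>0$ the zeros rescale to solutions of the Seiberg--Witten equations, so the origin is the only zero. The same holds for $t=0$, since the Dirac operators are invertible. Hence $BF(E_S)$ is the class of the linear part, which is the zero section $S^0 \to S^\lambda$.

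The zero section is homotopic to a section of $S^\lambda$ which equals $\infty$ outside a small interval and runs once around the fibre over that interval. It follows that $BF(E) = \pm\iota(BF(Z,c))$, where $\iota : \Pi \to \Pi(E)$ suspends a map over the interval and extends it by the constant map. The exact sequence of the pair $(S^1, pt)$ takes the form
\[
\Pi \xrightarrow{\ 1-\varepsilon\ } \Pi \xrightarrow{\ \iota\ } \Pi(E),
\]
where $\varepsilon$ is the action of the monodromy of $\mathrm{ind} - H^+$. Complex bundles over $S^1$ are trivial, so $\varepsilon = 1$ if $f_Y$ preserves the orientation of $H^+$, and $\varepsilon = -1$ otherwise. The map $\rho$ reverses this orientation. So does $\tau$, which exchanges two $3$-dimensional subspaces. Therefore the kernel of $\iota$ is $2\Pi$ if $j \le 1$ and is zero if $j \ge 2$. By (\ref{equ:bf}), $BF(E) \neq 0$.
\end{proof}

\section{Failure of finite generation and finite presentation}\label{sec:nfg}

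For a non-zero element $v$ of a lattice, let $\dv(v)$ be the largest integer dividing $v$.

\begin{proposition}\label{prop:crit}
Suppose that $X \cong Y_i \# N_j$ for $i = 1,2,\dots$, where each $Y_i$ is indefinite and $(b_+(Y_i),j)$ is admissible.
\begin{itemize}
\item[(1)] If $Y_i$ has an odd class $c_i \neq 0$ with $\dv(c_i) \to \infty$, then $M(X)$ is not finitely generated.
\item[(2)] If $Y_i$ has odd classes $c_i \neq c_i'$ with $\dv(c_i - c_i') \to \infty$, then $M(X)$ is not of type $FP_2$ over any non-zero commutative ring. Moreover the stabiliser of every non-zero $\alpha \in L_X$ is not finitely generated.
\end{itemize}
\end{proposition}
\begin{proof}
Choose diffeomorphisms $\psi_i : Y_i \# N_j \to X$ and put $f_i = \psi_i f_{Y_i} \psi_i^{-1}$. This element is non-trivial and has finite order. By Theorem \ref{thm:mono}, $\psi_i(c_i)$ and $\psi_i(c_i')$ are monopole classes of $f_i$. Their square $2\chi(Y_i) + 3\sigma(Y_i)$ does not depend on $i$. Since $M(X)$ preserves divisibility, (1) and the first assertion of (2) follow from Theorem \ref{thm:orbits}.

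Now write $\alpha$ as a multiple of a primitive element $\beta$. We show that $\psi_i$ can be chosen so that $\psi_i^{-1}(\beta)$ lies in $L' = L_{Y_i}$ and is not orthogonal to $c_i - c_i'$. The lattice $L'$ is indefinite, has rank at least $4$ and has the same parity as $L_X$. So $L' = H \oplus L''$, where $H$ has a basis $x,y$ with $x^2 = y^2 = 0$ and $x \cdot y = 1$. If $L'$ is odd, we can take $L''$ to be diagonal, with basis $e_1,\dots,e_r$. Consider the vectors
\[
x + ky, \qquad x + ky + e_1, \qquad 2x + 2ky + e_1 + \dots + e_r \qquad (k \in \Z),
\]
using the last two kinds only when $L'$ is odd. All are primitive. The first two kinds are not characteristic and realise every square that occurs in $L_X$. The third kind is characteristic in $L' \oplus L_{N_j}$ and realises every square congruent to $\sigma(X)$ modulo $8$. So $L'$ contains a primitive $\beta'$ which has the same square as $\beta$, and which is characteristic if and only if $\beta$ is.

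By Borel's density theorem \cite{bor}, $\mathrm{Aut}(L')$ acts irreducibly on $L' \otimes \mathbb{R}$. We may therefore assume that $\beta' \cdot (c_i - c_i') \neq 0$. Since $b_\pm(X) \ge 2$, the group $\mathrm{Aut}(L_X)$ is transitive on primitive vectors of given square and type \cite{wall1}. Since $X$ is the sum of an indefinite $4$-manifold and $S$, every automorphism of $L_X$ is induced by a diffeomorphism \cite{wall2}. So we can arrange that $\psi_i(\beta') = \beta$.

With this choice $f_i$ fixes $\alpha$, and $|\alpha \cdot \psi_i(c_i - c_i')| \ge \dv(c_i - c_i')$. Thus the monopole classes $\psi_i(c_i)$, $\psi_i(c_i')$ have unbounded pairing with $\alpha$, and so lie in infinitely many orbits of its stabiliser. Apply Theorem \ref{thm:orbits}(1) to the stabiliser.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fg} and \ref{thm:cp}(i)]
Let $E(n)_p$ be the elliptic surface obtained from $E(n)$ by one logarithmic transform of multiplicity $p$. Let $F_p$ be the class of the multiple fibre, which is primitive. The classes $\pm(np-p-1)F_p$ are odd classes \cite{fs}. By Gompf \cite{gom1},
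\[
E(n)_p \# S \cong \begin{cases} m(K3 \# S) & \text{if } n = 2m \text{ and } p \text{ is odd}, \\ 2n\CP \# 10n\CPb & \text{otherwise}. \end{cases}
\]
Furthermore $K3 \# \CP \cong 4\CP \# 19\CPb$ \cite{gs}. So each manifold $X$ in Theorem \ref{thm:fg} is diffeomorphic to $E(n)_p \# N_j$ for all even $p$, or for all odd $p$. The hypotheses on $n$ and $j$ say that $(2n-1,j)$ is admissible. Theorem \ref{thm:fg} now follows from Proposition \ref{prop:crit}(1).

For Theorem \ref{thm:cp}(i), put $k = b - 5a - 4j$. Then $a\CP \# b\CPb \cong E(n)_p \# k\CPb \# N_j$ for all even $p$. Let $e_1,\dots,e_k$ be the exceptional classes. By the blow-up formula, $\pm(np-p-1)F_p + e_1 + \dots + e_k$ are odd classes on $E(n)_p \# k\CPb$. Their difference has divisibility $2(np-p-1)$, so Proposition \ref{prop:crit}(2) applies.
\end{proof}

\section{Stabilisations of an arbitrary $4$-manifold}\label{sec:stab}

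The diffeomorphisms in this section come from a standard handle argument (compare \cite{gom1,bs}). We include it in order to keep track of spin structures.

\begin{lemma}\label{lem:cob}
Let $W$ be a cobordism between $4$-manifolds $A$ and $B$, built from $k$ handles of index $2$ and $l$ handles of index $3$. If $W$ is spin, or if neither $A$ nor $B$ is spin, then $A \# kS \cong B \# lS$.
\end{lemma}
\begin{proof}
The level between the $2$-handles and the $3$-handles is obtained from $A$ by surgery on $k$ null-homotopic circles. It is therefore the sum of $A$ and $k$ sphere bundles over $S^2$. Likewise it is the sum of $B$ and $l$ such bundles. If $W$ is spin, all the bundles are trivial. In a sum with a non-spin $4$-manifold, the non-trivial bundle can be replaced by the trivial one \cite{wall2}.
\end{proof}

Call a torus in a $4$-manifold \emph{simple} if it is a regular fibre in a cusp neighbourhood and its complement is simply-connected.

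\begin{lemma}\label{lem:log}
Suppose $Y$ has an odd class and contains a simple torus $T$. Then for every odd $p \ge 3$ there is an indefinite $4$-manifold $Y_p$ with $Y_p \# S \cong Y \# S$, which has odd classes $c_p \neq c_p'$ satisfying $\dv(c_p - c_p') \ge 2(p-1)$.
\end{lemma}
\begin{proof}
Let $Y^\circ$ be the complement of a tubular neighbourhood of $T$. Choose a basis $\mu,a,b$ of $H_1(\partial Y^\circ;\Z)$, where $\mu$ is the meridian and $a,b$ are push-offs of curves on $T$. If $Y^\circ$ is spin, its unique spin structure restricts on $\partial Y^\circ = T^3$ to the Lie group spin structure twisted by some $\xi \in H^1(T^3;\Z_2)$. It extends over a copy of $T^2 \times D^2$ with meridian $\mu'$ if and only if $\xi(\mu') = 1$. In this case we choose the basis so that $\xi(a) = 0$.

Let $Y_p$ be obtained by filling $Y^\circ$ with meridian $p\mu + a$. It is simply-connected. As $p$ is odd, it is spin if and only if $Y$ is. The curves $\mu$ and $p\mu + a$ meet once on the $2$-torus that they span, so they are the meridians of a genus one Heegaard splitting of $S^3$. Gluing $S^1 \times D^4$ to $Y^\circ \times [0,1]$ along $T^3 \times [0,1]$ therefore gives a cobordism from $Y$ to $Y_p$. This cobordism is the trace of a round $2$-handle, so it consists of one $2$-handle and one $3$-handle. If $Y$ is spin, then $\xi(\mu) = \xi(p\mu + a) = 1$. The spin structure on $T^3$ then extends over $S^1 \times D^4$, and the cobordism is spin. By Lemma \ref{lem:cob}, $Y_p \# S \cong Y \# S$.

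Let $T_p$ be the class of the core torus of the filling. Both $T$ and $T_p$ are primitive of square zero, so $Y_p$ is indefinite. The basic classes of $Y$ lie in $T^\perp$, which is rationally identified with $T_p^\perp$ in such a way that $T = pT_p$. With this identification, the formula of Fintushel--Stern \cite{fs} for a logarithmic transform in a cusp neighbourhood is
\[
\sum_c SW(Y_p,c)\,e^{c} = \Big(\sum_\kappa SW(Y,\kappa)\,e^{\kappa}\Big) \sum_{i=0}^{p-1} e^{(p-1-2i)T_p}.
\]
Fix an odd class $\kappa$ on $Y$. Among the finitely many odd classes $\kappa + 2iT$, let $\kappa_+$ and $\kappa_-$ be those with the largest and the smallest $i$. Reduce the formula modulo $2$ and take the extreme terms on the line through $\kappa$ in the direction $T$. This shows that $c_p = \kappa_+ + (p-1)T_p$ and $c_p' = \kappa_- - (p-1)T_p$ are odd classes. Their difference is $mT_p$ for an integer $m \ge 2(p-1)$.
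\end{proof}

We also need a uniform version of Wall's stabilisation theorem.

\begin{lemma}\label{lem:wall}
Let $\mathcal{A}$ be a finite set of $4$-manifolds. There is a $k$ such that $A \# kS \cong A' \# kS$ whenever $A$ and $A'$ are connected sums of copies of members of $\mathcal{A}$ with the same $b_+$, $b_-$ and parity.
\end{lemma}
\begin{proof}
Having the same $b_+$, $b_-$ and parity is a congruence on the free commutative monoid generated by $\mathcal{A}$. By R\'edei's theorem \cite{red}, this congruence is generated by finitely many pairs $(V,V')$. By Wall \cite{wall3}, there is a $k$ such that $V \# kS \cong V' \# kS$ for each of these pairs. Any two congruent sums are related by a sequence of replacements of $U \# V$ by $U \# V'$ or the reverse. After summing with $kS$, each replacement preserves the diffeomorphism type.
\end{proof}

\begin{proposition}\label{prop:geo}
Let $X$ be a $4$-manifold and $0 \le j \le 3$. For all sufficiently large $n$ such that $b_+(X) + n - 3j - 1$ is odd, we have $X \# nS \cong Y \# N_j$, where $Y$ is symplectic and contains a simple torus.
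\end{proposition}
\begin{proof}
By a \emph{block} we mean a spin symplectic $4$-manifold together with a symplectic torus of square zero whose complement is simply-connected. Write $\chi_h = (b_+ + 1)/2$. The $K3$ surface with an elliptic fibre is a block with $(\chi_h,\sigma) = (2,-16)$. J.~Park \cite[Theorem 2.2]{park} constructed blocks with any given signature in $16\Z$ and all sufficiently large $\chi_h$. (The torus is part of his construction; see also \cite{tor}.) Fix blocks $P_0$ and $P_1$ of signature zero with consecutive values of $\chi_h$, and a block $P_2$ of signature $16$.

Given blocks $A$ and $B$, form their symplectic sum $C$ along the tori \cite{gom2}. Changes of normal framing act transitively on the spin structures of $T^2 \times D^2$, so we may choose the gluing to respect the spin structures. A parallel torus in the neck has simply-connected complement. Indeed, this complement is the union of the two original complements and the product of $T^2$ with a pair of pants, and the fundamental group of that product is generated by two of its boundary components. So $C$ is a block, and $\chi_h$ and $\sigma$ add. If $B = K3$, the parallel torus is isotopic to a simple torus.

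Attaching $T^2 \times D^2 \times [0,1]$ gives a spin cobordism from $A \sqcup B$ to $C$ with handles of index $1,2,2,3$. The level after the $1$-handle is $A \# B$, so Lemma \ref{lem:cob} gives $C \# S \cong A \# B \# 2S$. By induction, an iterated sum $C$ of blocks $B_1,\dots,B_m$ satisfies
\begin{equation}\label{equ:dis}
C \# S \cong B_1 \# \cdots \# B_m \# mS.
\end{equation}

Choose $r \ge 0$ so that $\sigma' = \sigma(X) + 16j + r$ is divisible by $16$. If $X$ is spin we take $r = 0$, using Rokhlin's theorem, and otherwise we take $r > 0$. Fix $u \ge 1$ and $v \ge 0$ with $16(v-u) = \sigma'$. Every large integer is a non-negative integer combination of $\chi_h(P_0)$ and $\chi_h(P_1)$. So for large $n$ of the given parity we can sum copies of $P_0$ and $P_1$, then $v$ copies of $P_2$, and finally $u$ copies of $K3$, to obtain a block $C$ with
\[
b_+(C) = b_+(X) + n - 3j - 1, \qquad \sigma(C) = \sigma'.
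\]
The number $m$ of blocks used tends to infinity with $n$.

Put $Y = C \# r\CPb$. It is symplectic and contains a simple torus. The manifolds $Y \# N_j$ and $X \# nS$ have the same $b_+$, $b_-$ and parity. Let $k$ be given by Lemma \ref{lem:wall} for $\mathcal{A} = \{X, S, K3, P_0, P_1, P_2, \CPb\}$. By (\ref{equ:dis}), once $m,n \ge k$, each of the two manifolds is the sum of $kS$ and copies of members of $\mathcal{A}$. Hence they are diffeomorphic.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cp}(ii)]
The conclusions do not depend on the orientation, and $S$ admits an orientation reversing diffeomorphism. Taking $n_0$ large enough for both orientations of $X$, we may assume that $b = b_+(X_n)$ is good. Put $j = 0$ if $b$ is even, $j = 1$ if $b \equiv 3 \pmod 4$, and $j = 3$ if $b \equiv 13 \pmod{16}$. For large $n$ the pair $(b - 3j - 1, j)$ is admissible, and Proposition \ref{prop:geo} gives $X_n \cong Y \# N_j$. The canonical class of $Y$ is an odd class by Taubes \cite{tau}. By Lemma \ref{lem:log}, $X_n \cong Y_p \# N_j$ for all odd $p \ge 3$, and Proposition \ref{prop:crit}(2) applies. This proves Theorem \ref{thm:main}.

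Any blow-up of $Y$ is again symplectic, contains a simple torus and has the same $b_+$. So when $n \ge n_0$ and $b_+(X_n)$ is good, the same argument applies to $X_n \# k\CPb$ for every $k \ge 0$. Taking $X = \CP \# \CPb$ gives Theorem \ref{thm:cp}(ii).
\end{proof}

\section{The classifying space}\label{sec:bdiff}

We use the following case of the gluing formula of Baraglia--Konno \cite{bk1}. Let $c$ be an odd class on $Y$. Consider a family over a closed surface $\Sigma$ which is the fibrewise sum of the constant family $Y$ and a spin family with fibre $2S$. Then its mod $2$ families Seiberg--Witten invariant for $c$ equals $\langle w_2(H^+), [\Sigma] \rangle$, where $H^+$ is the positive bundle of the second family.

\begin{proof}[Proof of Theorem \ref{thm:bdiff}]
If $b_+(X_n)$ is even, then $\pi_1(B\Diff(X_n))$ is not finitely presented by Theorem \ref{thm:main}, and we are done. Suppose $b_+(X_n)$ is odd. Apply Proposition \ref{prop:geo} to $X \# (n-1)S$ with $j=0$, and then Lemma \ref{lem:log}. This gives $X_n \cong Y_p \# 2S$ for all odd $p \ge 3$, with odd classes $c_p, c_p'$ on $Y_p$ of a fixed square $e$ and $\dv(c_p - c_p') \to \infty$.

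The boundary Dehn twist of the punctured $S$ is trivial, as one sees by rotating one factor. So $\rho^2$ is isotopic to the identity relative to the boundary. Hence there is a smooth bundle over $\mathbb{RP}^2$ whose fibre is the punctured $S$, which is trivialised near the boundary and has monodromy $\rho$. The trivialisation determines a fibrewise spin structure. Pull this bundle back under the two projections from $B = \mathbb{RP}^2 \times \mathbb{RP}^2$ and sum both pullbacks with the constant family $Y_p$. We obtain a family $E_p \to B$ with fibre $X_n$. The positive bundle of the $2S$ summand has $w_2 = x_1x_2$, where $x_1,x_2 \in H^1(B;\Z_2)$ are the standard generators.

Give $E_p$ any fibrewise metric. Let $U$ and $U'$ be the subsets of $B$ over which there is no solution for $c_p$ and for $c_p'$ respectively. They are open by the compactness of the moduli spaces. For every smooth map from a closed surface to $U$, the families invariant of the pullback for $c_p$ vanishes. By the gluing formula, $x_1x_2$ restricts to zero on $U$. Similarly it restricts to zero on $U'$. Since $(x_1x_2)^2 \neq 0$, the sets $U$ and $U'$ do not cover $B$. So some fibre carries solutions for both $c_p$ and $c_p'$.

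Now suppose that $B\Diff(X_n)$ has a model with finite $4$-skeleton. Thicken this skeleton to a compact smooth manifold $K$ with boundary. By the equivalence of smooth and continuous bundles \cite{mw}, there is a smooth family over $K$ of which every $E_p$ is a smooth pullback. Fix a fibrewise metric on this family. Cover $K$ by finitely many compact trivialising sets and apply Lemma \ref{lem:finite}. This bounds $\dv(c-c')$ for distinct classes $c,c'$ of square $e$ that have solutions on a common fibre. Pulling the metric back to $E_p$ for large $p$ contradicts the previous paragraph.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bar1} D. Baraglia, On the mapping class groups of simply connected smooth $4$-manifolds, \emph{Algebr. Geom. Topol.} \textbf{26} (2026), 1635--1653.

\bibitem{bar2} D. Baraglia, Exotic diffeomorphisms of reducible $4$-manifolds with odd $b_+$, arXiv:2606.31295.

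\bibitem{bk1} D. Baraglia, H. Konno, A gluing formula for families Seiberg--Witten invariants, \emph{Geom. Topol.} \textbf{24} (2020), 1381--1456.

\bibitem{bk2} D. Baraglia, H. Konno, On the Bauer--Furuta and Seiberg--Witten invariants of families of $4$-manifolds, \emph{J. Topol.} \textbf{15} (2022), 505--586.

\bibitem{bt} D. Baraglia, J. Tomlin, Exotic diffeomorphisms of $4$-manifolds with $b_+=2$, arXiv:2511.13976.

\bibitem{bau} S. Bauer, A stable cohomotopy refinement of Seiberg--Witten invariants: II, \emph{Invent. Math.} \textbf{155} (2004), 21--40.

\bibitem{bf} S. Bauer, M. Furuta, A stable cohomotopy refinement of Seiberg--Witten invariants: I, \emph{Invent. Math.} \textbf{155} (2004), 1--19.

\bibitem{baum} G. Baumslag, Wreath products and finitely presented groups, \emph{Math. Z.} \textbf{75} (1961), 22--28.

\bibitem{bs} R. \.I. Baykur, N. Sunukjian, Round handles, logarithmic transforms and smooth $4$-manifolds, \emph{J. Topol.} \textbf{6} (2013), 49--63.

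\bibitem{bor} A. Borel, Density and maximality of arithmetic subgroups, \emph{J. Reine Angew. Math.} \textbf{224} (1966), 78--89.

\bibitem{cor} Y. de Cornulier, Finitely presented wreath products and double coset decompositions, \emph{Geom. Dedicata} \textbf{122} (2006), 89--108.

\bibitem{fs} R. Fintushel, R. Stern, Rational blowdowns of smooth $4$-manifolds, \emph{J. Differential Geom.} \textbf{46} (1997), 181--235.

\bibitem{fre} M. Freedman, The topology of four-dimensional manifolds, \emph{J. Differential Geom.} \textbf{17} (1982), 357--453.

\bibitem{gia} J. Giansiracusa, The stable mapping class group of simply connected $4$-manifolds, \emph{J. Reine Angew. Math.} \textbf{617} (2008), 215--235.

\bibitem{gom1} R. Gompf, Sums of elliptic surfaces, \emph{J. Differential Geom.} \textbf{34} (1991), 93--114.

\bibitem{gom2} R. Gompf, A new construction of symplectic manifolds, \emph{Ann. of Math.} \textbf{142} (1995), 527--595.

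\bibitem{gs} R. Gompf, A. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{hkw} B. Hanke, D. Kotschick, J. Wehrheim, Dissolving four-manifolds and positive scalar curvature, \emph{Math. Z.} \textbf{245} (2003), 545--555.

\bibitem{il} M. Ishida, C. LeBrun, Curvature, connected sums, and Seiberg--Witten theory, \emph{Comm. Anal. Geom.} \textbf{11} (2003), 809--836.

\bibitem{kon} H. Konno, The homology of moduli spaces of $4$-manifolds may be infinitely generated, arXiv:2310.18695.

\bibitem{kl} H. Konno, J. Lin, Homological instability for moduli spaces of smooth $4$-manifolds, arXiv:2211.03043.

\bibitem{kro} P. Kronheimer, Minimal genus in $S^1 \times M^3$, \emph{Invent. Math.} \textbf{135} (1999), 45--61.

\bibitem{mw} C. M\"uller, C. Wockel, Equivalences of smooth and continuous principal bundles with infinite-dimensional structure group, \emph{Adv. Geom.} \textbf{9} (2009), 605--626.

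\bibitem{park} J. Park, The geography of spin symplectic $4$-manifolds, \emph{Math. Z.} \textbf{240} (2002), 405--421; arXiv:math/0008161.

\bibitem{qui} F. Quinn, Isotopy of $4$-manifolds, \emph{J. Differential Geom.} \textbf{24} (1986), 343--372.

\bibitem{red} L. R\'edei, \emph{The theory of finitely generated commutative semigroups}, Pergamon Press, 1965.

\bibitem{rub1} D. Ruberman, An obstruction to smooth isotopy in dimension $4$, \emph{Math. Res. Lett.} \textbf{5} (1998), 743--758.

\bibitem{rub2} D. Ruberman, A polynomial invariant of diffeomorphisms of $4$-manifolds, \emph{Geom. Topol. Monogr.} \textbf{2} (1999), 473--488.

\bibitem{sul} D. Sullivan, Infinitesimal computations in topology, \emph{Publ. Math. IH\'ES} \textbf{47} (1977), 269--331.

\bibitem{tau} C. Taubes, The Seiberg--Witten invariants and symplectic forms, \emph{Math. Res. Lett.} \textbf{1} (1994), 809--822.

\bibitem{tom} J. Tomlin, A general connected sum formula for the families Bauer--Furuta invariant, arXiv:2510.14201.

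\bibitem{tor} R. Torres, Geography of spin symplectic $4$-manifolds with abelian fundamental group, arXiv:1006.1349.

\bibitem{wall1} C. T. C. Wall, On the orthogonal groups of unimodular quadratic forms, \emph{Math. Ann.} \textbf{147} (1962), 328--338.

\bibitem{wall2} C. T. C. Wall, Diffeomorphisms of $4$-manifolds, \emph{J. London Math. Soc.} \textbf{39} (1964), 131--140.

\bibitem{wall3} C. T. C. Wall, On simply-connected $4$-manifolds, \emph{J. London Math. Soc.} \textbf{39} (1964), 141--149.

\end{thebibliography}

\end{document}
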